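\documentclass[11pt]{article}

\usepackage{fullpage}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ol}{\overline}
\newcommand{\mc}{\mathcal}
\newcommand{\din}{\partial^{\textrm{in}}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title{A circle of half-plane forest fires with boundary ignitions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In the half-plane forest fire process, trees grow at rate $1$ on the upper half of the triangular lattice, and clusters burn when they are ignited from the boundary. We classify the translation-invariant versions of this process, up to a fixed time beyond the critical time if burnt vertices recover, and for all times if they do not.

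No infinite cluster emerges during that period, as van den Berg and Nolin expected. Nevertheless, the process is not unique. Every version carries a phase in $\RR/\ZZ$, encoded in the times of its largest fires, and each phase corresponds to exactly one version. These versions have mutually singular laws. The processes in boxes of size $N$, seen from the boundary, converge along a subsequence if and only if $\log\log N$ converges modulo $\log\frac{13}{12}$.
\end{abstract}

\section{Introduction}

\subsection{Background and motivation}

Let $\TT$ be the triangular lattice, with vertex set $\ZZ+e^{i\pi/3}\ZZ$, and let $\HH$ consist of the vertices with nonnegative imaginary part. All vertices of $\HH$ start vacant, and they become occupied at rate $1$. Each vertex in the row just below $\HH$ is hit by lightning at rate $\zeta\in(0,\infty)$, and the occupied cluster next to it then burns instantly. In the process \emph{with recoveries}, burnt vertices are vacant and can become occupied again. In the process \emph{without recoveries}, they are never occupied again. If there were no lightning we would see the \emph{pure birth} process, which at time $t$ is site percolation with parameter $1-e^{-t}$, and is critical at $t_c=\log 2$.

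This is a variant of the Drossel--Schwabl model \cite{DS}, the standard example of self-organized criticality in percolation. Unlike in that model, no parameter has to be sent to $0$ to produce fires of all sizes. In a finite domain the rules define a Markov chain. In $\HH$ they determine the evolution up to time $t_c$, because clusters are finite until then. Immediately after $t_c$, arbitrarily distant ignitions can matter, and it is not clear that the rules still determine a process.

Graf \cite{Gr14,Gr16} constructed a half-plane process with recoveries as a subsequential limit of finite systems, under the additional rule that infinite clusters burn at once. He asked whether this rule is ever used. Van den Berg and Nolin \cite{BN24} showed that no infinite cluster emerges when there are no recoveries. They expected the same to be true with recoveries up to some time $\hat t>t_c$, and left this open. It has also remained open, with or without recoveries, whether the half-plane process is unique, and whether the finite systems converge.

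We confirm the expectation of \cite{BN24}, and we show that both uniqueness and convergence fail. The failure can be described completely: the process remembers exactly one number about the way the infinite-volume limit was taken.

\subsection{Main results}

We attach to each $v\in\HH$ a Poisson clock of rate $1$. With recoveries, all its rings are called \emph{births}; without recoveries, only the first one is. For $y\in\ZZ$, the vertex lying below the pair $\{y-1,y\}$ carries a Poisson clock of rate $\zeta$, which we regard as located at $y$. A ring of this clock at time $s$ is the \emph{ignition} $(y,s)$. All clocks are independent. The time interval is
\[
I=[0,\hat t\,]\ \text{ with recoveries},\qquad I=[0,\infty)\ \text{ without recoveries},
\]
where $\hat t>t_c$ is a universal constant chosen in Section~\ref{sec:construction}. All results apply to both versions, and to every $\zeta\in(0,\infty)$.

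\begin{definition}\label{def:solution}
Given the clocks, a \emph{solution} is a family of c\`adl\`ag functions $s\in I\mapsto\eta_s(v)\in\{0,1\}$, $v\in\HH$, with $\eta_0\equiv0$, obeying the following rules.
\begin{enumerate}[(i)]
\item A vacant vertex (state $0$) becomes occupied (state $1$) exactly when it has a birth.
\item The vertices that become vacant at time $s$ form a union of occupied clusters of $\eta_{s-}$. These clusters are called \emph{fires}.
\item An ignition $(y,s)$ burns the cluster of $\eta_{s-}$ containing $y-1$ or $y$, if there is one. A finite cluster cannot burn in any other way.
\end{enumerate}
\end{definition}

Infinite clusters are allowed, but not required, to burn spontaneously, so the processes of \cite{Gr16} and \cite{BN24} are both covered. No measurability or adaptedness is assumed. We write $B_n=\{v\in\HH:|v|\le n\}$.

\begin{theorem}\label{thm:finite}
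Almost surely, for every $n$ there exists $n'<\infty$ such that, in every solution and at all times in $I$, each occupied cluster meeting $B_n$ is contained in $B_{n'}$.
\end{theorem}

For $s>t_c$, let $\ell(s)=(s-t_c)^{-4/3}$, which is comparable to the characteristic length of the pure birth process. A fire at a time $s\in(t_c,\hat t\,]$ is called \emph{great} if it meets $B_{\ell(s)^{1.02}}$ and is not contained in $B_{\ell(s)^{1.06}}$. We then call $s$ a \emph{great time}. (The two exponents are just convenient numbers between $1$ and $\frac{13}{12}$.) For $x>1$, set
\[
\Phi(x)=\frac{\log\log x}{\log(13/12)}\ \bmod 1\ \in\RR/\ZZ .
\]

\begin{theorem}\label{thm:phase}
Almost surely, in every solution the great times form a sequence $s_1>s_2>\cdots$ tending to $t_c$, and
\[
\log\ell(s_{k+1})=\tfrac{13}{12}\log\ell(s_k)+O(k).
\]
The sequence $\Phi(\ell(s_k))$ converges. Its limit, called the \emph{phase} of the solution, does not change if the origin is moved to another point of $\ZZ$.
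\end{theorem}

Our main result says that the phase can be anything, and that it determines everything else.

\begin{theorem}\label{thm:main}
For each $\phi\in\RR/\ZZ$, there is almost surely exactly one solution $\eta^\phi$ with phase $\phi$. Moreover:
\begin{enumerate}[(i)]
\item The process $\eta^\phi$ is adapted to the clocks, and it commutes with horizontal translations.
\item The laws of the processes $\eta^\phi$, $\phi\in\RR/\ZZ$, are mutually singular.
\item If $\eta$ is a random solution whose joint law with the clocks is invariant under horizontal translations, then $\eta=\eta^\varphi$ for a random phase $\varphi$ independent of the clocks.
\end{enumerate}
\end{theorem}

Finally, we identify the limits of finite systems. Let $D_N$ be either the hexagon with side length $N$ studied in \cite{BN24}, ignited along its whole boundary, or a horizontal strip with periodic boundary conditions, of height and circumference between $N$ and $3N$, ignited along its top and bottom rows. We put the origin in the middle of the bottom row, so that $D_N$ agrees with $\HH$ in $B_{N/3}$. Let $\eta^{N}$ be the forest fire process in $D_N$, driven by the clocks of $\HH$ in $B_{N/3}$ and by independent clocks elsewhere.

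\begin{theorem}\label{thm:limits}
Let $N_j\to\infty$. If $\Phi(N_j)\to\phi$, then for all $n\ge 1$ and $t\in I$,
\[
\PP\big(\eta^{N_j}\text{ and }\eta^\phi\text{ agree in $B_n$ throughout }[0,t]\big)\longrightarrow1 .
\]
If $\Phi(N_j)$ does not converge, then $\eta^{N_j}$ does not converge in law. In particular, the full sequence $(\eta^N)$ has no limit.
\end{theorem}

\subsection{Discussion}

\subsubsection{Consequences for Graf's process}

In Graf's formulation, a cluster burns as soon as it reaches the boundary row. Births in that row then act as ignitions, so this is our process with recoveries and $\zeta=1$. Theorem~\ref{thm:finite} shows that his rule for infinite clusters is not used up to time $\hat t$.

Graf's existence theorem (\cite{Gr14} for the square lattice, see \cite{Gr16} for $\TT$) states that subsequential limits of the processes on periodic strips are translation-invariant solutions on all of $[0,\infty)$, in which infinite clusters burn at once. Applying it along a sequence with $\Phi(N_j)\to\phi$ gives, by Theorem~\ref{thm:limits}, such a process which equals $\eta^\phi$ up to time $\hat t$. Hence \emph{Graf's process on $[0,\infty)$ has uncountably many mutually singular versions}. This is the only place where we use Graf's theorem.

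With recoveries, we do not know whether infinite clusters emerge after time $\hat t$, nor whether the phase still determines the process then. Our proofs are restricted to $\TT$ because they use exact critical exponents.

\subsubsection{Origin of the phase, and earlier work}

A great fire at time $s$ leaves the origin in a pocket of size about $\ell(s)$, sealed off by burnt vertices. A given boundary point has probability of order $\ell(s')^{-13/12}$ to ignite the large cluster of this pocket by time $s'$. So the next great fire occurs when $\ell(s')\approx\ell(s)^{12/13}$. Each step multiplies $\log\ell$ by $\frac{12}{13}$ and adds a noise of order $1$. On the scale of $\log\log\ell$ the noise is summable, which produces the phase. On the scale of $\log\ell$ the map is a contraction, which is why nothing else is remembered.

The exponent $\frac{13}{12}$ is due to Graf \cite{Gr16}, and the scale $N^{12/13}$ of the first large fire in a box appears in \cite{BN24}. Nested sequences of fires were studied for volume-frozen percolation and for bulk ignitions in \cite{BKN,LN}. There the iteration amplifies fluctuations, in contrast with the contraction above.

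We take from \cite{BN24} the use of boundary points from which a critical arm escapes the early fires, and the use of critical semi-circuits to confine clusters. The cones of that paper cost a power of the scale, which we cannot afford, so we replace them by a nearly flat region. Recoveries are controlled through passage sites and six-arm events, an idea of Kiss, Manolescu and Sidoravicius \cite{KMS}. Paths with the fewest passage sites, and an induction on scales, were used for this purpose in \cite{BN22}. We need a local form of these results, valid arbitrarily close to the boundary, and we give a short proof of it.

\subsection{Organization of the paper}

Section~\ref{sec:perc} collects the percolation estimates. In Section~\ref{sec:walls} we construct firewalls, which are semi-circuits that only one fire can cross, and we prove Theorem~\ref{thm:finite}. Section~\ref{sec:great} describes the great fires and proves Theorem~\ref{thm:phase}. Theorems~\ref{thm:main} and~\ref{thm:limits} are proved in Section~\ref{sec:class}.

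\section{Near-critical percolation in 2D}\label{sec:perc}

\subsection{Setting and notations}

The \emph{height} of a vertex $v$ is $\im v$. We write $B_r(z)=\{v\in\HH:|v-z|\le r\}$ and $A_{r,R}(z)=B_R(z)\setminus B_r(z)$, and we omit $z$ when $z=0$. For a set $\chi\subseteq\HH$, $\ol\chi$ is the union of $\chi$ and its neighbors in $\HH$, and $\din\chi$ is the set of vertices of $\chi$ having a neighbor in $\HH\setminus\chi$. Paths are self-avoiding. A \emph{semi-circuit} is a path in $\HH$ from a negative integer to a positive integer. Its \emph{inside} is the finite set of other vertices that it separates from infinity.

A vertex is \emph{$t$-occupied} if it has had a birth by time $t$, and \emph{$t$-vacant} otherwise. In any solution, a vertex occupied at time $t$ is $t$-occupied, and the converse holds for vertices that have not burnt yet. A connected set of occupied vertices stays occupied until it burns all at once. We set
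\[
t(n)=t_c+n^{-3/4},
\]
so that $\ell(t(n))=n$. Note that larger scales correspond to earlier times.

The \emph{shadow} of an ignition $(y,s)$ is the set of vertices joined to $y-1$ or $y$ by an $s$-occupied path. The \emph{radius} of the ignition is the largest distance from $y$ to a vertex of the shadow ($0$ if it is empty). Shadows depend only on the clocks, and in every solution a fire is contained in the shadow of the ignition that causes it.

Constants $c,C\in(0,\infty)$ may change from line to line. They are universal in estimates that do not involve ignitions, and may depend on $\zeta$ otherwise.

\subsection{Classical properties}

We use duality, the Harris inequality, and the following facts. They come from Kesten's near-critical theory \cite{Ke,No} and the arm exponents of \cite{SW}; see also \cite[Section~2]{BN24}. The absence of correction terms in (i) and (ii) is due to Du, Gao, Li and Zhuang \cite{DGLZ}.

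\begin{enumerate}[(i)]
\item \emph{Crossings.} The characteristic length at time $t$ is comparable to $|t-t_c|^{-4/3}$. Thus a rectangle of fixed shape and size $n$ has $t$-occupied and $t$-vacant crossings with probability bounded below when $|t-t_c|\le n^{-3/4}$ (RSW bounds). For $t<t_c$ a $t$-occupied crossing, and for $t>t_c$ a $t$-vacant crossing, has probability at most $C\exp(-cn|t-t_c|^{4/3})$.

\item \emph{One arm.} For $1\le m<n$ and $|t-t_c|\le n^{-3/4}$, the probability that a $t$-occupied path crosses $A_{m,n}$ is comparable to $(m/n)^{1/3}$. The probability that such a path joins $0$ to $B_n^c$ is comparable to $n^{-1/3}$.

\item \emph{Several arms.} At time $t_c$, the probability that $A_{m,n}$ is crossed by three disjoint paths, two occupied and one vacant, is at most $C(m/n)^2$. The probability that a full annulus with radii $m<n$ is crossed by six disjoint paths, two occupied and four vacant, is at most $C(m/n)^{2.8}$ (the exponent is $\frac{35}{12}$).
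\end{enumerate}

Gluing crossings on dyadic scales gives two consequences of (i).

\begin{enumerate}[(i)]\setcounter{enumi}{3}
\item For $1\le K\le n$, there is a $t(n)$-vacant semi-circuit in $A_{n/K,n}$ with probability at least $1-CK^{-c}$.

\item For $K\ge\frac12$ and $n$ large, consider the event that some infinite $t(n)$-occupied path starts in $B_{Kn}$ and stays in $\{v:\im v\ge\max(|\re v|,Kn/4)\}$. Its probability is at least $c$, and at least $1-Ce^{-cK}$.
\end{enumerate}

Let $\mathrm{Arm}(n)$ be the event that a $t_c$-occupied path joins $0$ to $B_n^c$. By (ii) and independence, for any $\rho\ge1$ and any event $E$ depending only on the clocks in $A_{\rho/4,4\rho}$,
\begin{equation}\label{eq:decouple}
\PP(\mathrm{Arm}(n)\cap E)\le Cn^{-1/3}\,\PP(E).
\end{equation}

The next lemma is the up-to-constants form of an estimate from \cite{Gr16,BN24}.

\begin{lemma}\label{lem:ignition}
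For $y\in\ZZ$ and $n\ge1$, the probability that some ignition $(y,s)$ with $s\le t(n)$ has radius at least $n$ is at most $Cn^{-13/12}$. This event depends only on the clocks in $B_{n+2}(y)$.
\end{lemma}

\begin{proof}
An ignition at time $s$ has radius at least $n$ with probability at most $Cn^{-1/3}$ if $t_c\le s\le t(n)$. If $s=t_c-u$, we apply (ii) up to distance $n/2$ and (i) beyond, and get the bound $Cn^{-1/3}\exp(-cnu^{4/3})$. Integrating against $\zeta\,ds$ gives $Cn^{-1/3}n^{-3/4}$.
\end{proof}

\subsection{Percolation in a nearly flat region}

Fix $b=0.96$, and note that $\frac{13}{12}b=1.04>1$. For a large power of two $n_*$, let
\[
U=\{v\in\HH:\ |\re v|\le n_*\ \text{ or }\ \im v\ge|\re v|^b\}.
\]
This region contains the cone $\{\im v\ge|\re v|\}$, and
\begin{equation}\label{eq:U}
\im v\ge\tfrac12|v|^b\quad(v\in U,\ |v|>2n_*),\qquad
\operatorname{dist}(y,U)\ge\tfrac14|y|^b\quad(y\in\ZZ,\ |y|>4n_*).
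\end{equation}
So early fires will tend to miss $U$. On the other hand, confining an arm to $U$ costs only a constant factor.

\begin{lemma}\label{lem:flat}
There is a universal choice of $n_*$ such that, for all large $n$, there is an event $\mc A(n)$ with the following properties. It is increasing in the $t_c$-configuration in $B_{2n+1}$, it implies $\mathrm{Arm}(2n)$, and $\PP(\mc A(n))\ge cn^{-1/3}$. On $\mc A(n)$, every path in $U$ from $B_{n/2}$ to $B_{2n}^c$ contains a vertex joined to $0$ by a $t_c$-occupied path in $U\cap B_{2n+1}$.
\end{lemma}

\begin{proof}
We first explain how to \emph{trim} a semi-circuit $\beta$. Take its last vertex in $U^c$ with negative real part (its first vertex, if there is none), and then its next vertex in $U^c$ (its last vertex, if there is none). The part $\beta'$ of $\beta$ between these two vertices lies in $U$, except possibly for its ends. From an end $z\in U^c$, follow the lattice segment going down and away from the imaginary axis. It reaches $\ZZ$ within $U^c$, after at most $2|\re z|^b$ steps. Together with these segments, $\beta'$ forms a semi-circuit.

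Suppose that at time $t_c$, $\mathrm{Arm}(4n)$ occurs but $0$ is not joined to $B_n^c$ within $U$. By duality, some semi-circuit in $B_{n+1}$ consists of vertices that are vacant or in $U^c$. Trim it. The occupied arm must meet one of the added segments, say the one starting at $z$. Let $\rho\ge n_*$ be the power of two with $\rho\le|\re z|<2\rho$. The segment lies in $B_{10\rho^b}(w)$, where $w$ belongs to a fixed set of $C\rho^{1-b}$ integers with $\rho\le|w|\le2\rho$. The annulus $A_{10\rho^b,\rho/2}(w)$ is then crossed by two disjoint parts of the arm. It is also crossed by the vacant path $\beta'\cap U$, which goes to the other side of the imaginary axis. By (iii) and \eqref{eq:decouple}, the situation under consideration has probability at most
\[
Cn^{-1/3}\sum_{\rho\ge n_*}\rho^{1-b}\rho^{-2(1-b)}\le Cn_*^{-(1-b)}n^{-1/3}.
\]
For $n_*$ large, this is at most $\frac12\PP(\mathrm{Arm}(4n))$. Hence $0$ is joined to $B_n^c$ within $U$ with probability at least $cn^{-1/3}$.

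Let $\mc A(n)$ be the event that, at time $t_c$, $0$ is joined to $B_{2n}^c$ within $U$ and there is an occupied semi-circuit $\beta$ in $A_{n/2,n}$. The lower bound follows from RSW and the Harris inequality. Trimming $\beta$ gives a semi-circuit in $A_{n/2,2n}$. Thus every path in $U$ from $B_{n/2}$ to $B_{2n}^c$, including the arm from $0$, meets the occupied path $\beta'\cap U$.
\end{proof}

\section{Firewalls}\label{sec:walls}

\subsection{Recoveries and leaky balls}

Let $\sigma$ be the set of vertices whose birth clock rings during $(t_c,\hat t\,]$. It has density $\delta=1-e^{-(\hat t-t_c)}$, and it is independent of the $t_c$-configuration. In this subsection, ``occupied'' and ``vacant'' refer to that configuration, and all balls stay away from $\ZZ$.

If a cluster $\chi$ burns after time $t_c$, all of $\ol\chi$ is vacant just afterwards. Until time $\hat t$, a path can then enter $\ol\chi$ only at vertices of $\sigma$. The following event is the local trace of such a path.

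\begin{definition}\label{def:leaky}
A ball $B=B_r(z)$ is \emph{leaky} if there exist a set $\chi$, and a path $\pi$ in $B$ with both ends in $\din B$, such that:
\begin{enumerate}[(a)]
\item $\chi\cap B$ is a union of occupied clusters of the configuration restricted to $B$, each of which meets $\din B$;
\item the vertices of $\pi\cap\ol\chi$, called \emph{passage sites}, all belong to $\sigma$, and one of them lies in $B_{r/2}(z)$;
\item two vertices of $\pi$ between which $\pi$ visits a passage site are never joined by a path in $B\setminus\ol\chi$.
\end{enumerate}
\end{definition}

Since $\chi$ is arbitrary outside $B$, this event depends only on the clocks in $B$. Denote its probability by $q(r)$.

\begin{lemma}\label{lem:leaky}
If $\delta$ is small enough, then $q(r)\le C\delta r^{-1/2}$ for all $r\ge10$.
\end{lemma}

\begin{proof}
Let $R=Mr$, with $M$ a large constant, and suppose that a ball $B$ of radius $R$ is leaky, with witnesses $\chi$ and $\pi$. If $B_r(z)\subseteq B\setminus\din B$ and $B_{r/2}(z)$ contains a passage site, then $B_r(z)$ is leaky too: keep $\chi$, and take the excursion of $\pi$ in $B_r(z)$ through that site.

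Fix $CM^2$ centers such that each vertex of $B$ is within distance $r/2$ of one of them. Let $x$ be a passage site within distance $R/2$ of the middle of $B$, and let $z$ be a center with $|x-z|\le r/2$. Then $B_r(z)$ is leaky. If $A=A_{3r,R/4}(z)$ contains a passage site, we obtain a second leaky ball of radius $r$, disjoint from the first. This case has probability at most $CM^4q(r)^2$.

Assume now that $A$ contains no passage site. Then $\pi$ contains two crossings $\pi_1,\pi_2$ of $A$ that avoid $\ol\chi$, one before $x$ and one after. By (c), they are not connected in $A\setminus\ol\chi$. By duality, each of the two sectors of $A$ between them contains a crossing of $A$ made of vertices of $\ol\chi$.

Let $S$ be one of these sectors. By (a), each vertex of $\chi\cap S$ is joined within $\chi\cap S$ to the inner or the outer boundary of $A$. Let $a$ be the largest distance from $z$ to a vertex joined in this way to the inner boundary ($a=3r$ if there is none). Unless $a+5\ge R/4$, the crossing by $\ol\chi$ provides a vertex of $\chi\cap S$ at a distance in $(a,a+5)$ from $z$, and that vertex must be joined to the outer boundary. So $\chi\cap S$ crosses both $A_{3r,a}(z)$ and $A_{a+5,R/4}(z)$.

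Cut $A$ into dyadic annuli. By the previous paragraph, we can discard at most four of them so that the remaining ones form at most three annuli, each crossed by a path of $\chi$ in both sectors. In each of these annuli, no occupied path joins one of the two crossings to a neighbor of $\pi_1\cup\pi_2$, since it would belong to $\chi$. By duality, each occupied crossing is separated from $\pi_1$ and from $\pi_2$ by vacant crossings. This gives six disjoint arms. Summing over the discarded annuli and using (iii), the probability of this pattern is at most $C(\log M)^4M^{-2.8}\le CM^{-2.7}$. The pattern is independent of the clocks in $B_r(z)$. Summing over $z$, we obtain
\[
q(Mr)\le CM^4q(r)^2+CM^{-0.7}q(r).
\]
Fix $M$ with $CM^{-0.7}\le\frac12M^{-1/2}$. A leaky ball meets $\sigma$, so $q(r)\le CM^2\delta$ for $10\le r\le10M$. For $\delta$ small, induction now gives $q(M^jr)\le M^{-j/2}q(r)$ for these $r$ and all $j\ge0$.
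\end{proof}

\subsection{Construction of firewalls}\label{sec:construction}

\begin{definition}\label{def:wall}
A \emph{firewall at scale $n$} is a pair $W=(\chi,\gamma)$, with $\ol\chi\subseteq A_{2n,9n}$, such that:
\begin{enumerate}[(a)]
\item $\chi$ is a connected set of $t_c$-occupied vertices containing a semi-circuit;
\item $\gamma\subseteq\ol\chi$ is a semi-circuit on which no birth occurs in $I$ after time $t_c$;
\item every ignition $(y,s)$ with $s\le t_c$ and $1.5n\le|y|\le9.5n$ has radius less than $n/4$, and its shadow misses $\ol\chi$.
\end{enumerate}
We say that $W$ is \emph{in $A_{r,R}$} if $r\le n$ and $10n\le R$.
\end{definition}

Let $\mc W_n$ be the event that a firewall at scale $n$ exists. It depends only on the clocks in $A_{n,10n}$, and not on the ignitions after $t_c$.

\begin{proposition}\label{prop:wall}
There is a universal $\hat t>t_c$ such that $\PP(\mc W_n)\ge c$ for all large $n$. Consequently, for $r$ large and $R>r$, there is a firewall in $A_{r,R}$ with probability at least $1-C(r/R)^c$.
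\end{proposition}

\begin{proof}
Fix integers $x^+\in[5n,6n]$ and $x^-\in[-6n,-5n]$, and let $d(v)=\min(|v-x^+|,|v-x^-|)$. Let $V$ be the set of $v\in A_{3n,8n}$ such that $v-x^+\in U$ if $\re v\ge0$, and $v-x^-\in U$ if $\re v<0$. Let $\mc J$ be the event that a $t_c$-occupied path in $V$ joins $x^-$ to $x^+$.

The event $\mc J$ occurs if the translates of $\mc A(n/2)$ to $x^-$ and $x^+$ occur, and a $t_c$-occupied path joins $B_{n/4}(x^-)$ to $B_{n/4}(x^+)$ in $A_{3n,8n}$ above height $n/10$. Hence $\PP(\mc J)\ge c_0n^{-2/3}$, with $c_0$ universal. On $\mc J$, both $x^-$ and $x^+$ have arms to distance $n$. So, as in \eqref{eq:decouple},
\begin{equation}\label{eq:decouple2}
\PP(\mc J\cap E)\le Cn^{-2/3}\,\PP(E)
\end{equation}
whenever $E$ depends only on the clocks in a set $\{\rho/4<d\le4\rho\}$.

For each power of two $\rho\ge2n_*$, let $h=\rho^b/10$. Cover the vertices $v\in V$ with $\rho<d(v)\le2\rho$ by at most $C\rho^{2(1-b)}$ balls $B_{h/2}(z)$, centered at such vertices. We call the doubled balls $B_h(z)$ \emph{test balls}. By \eqref{eq:U}, their centers have height at least $5h$. Let $V^+$ be the union of $V$ and the test balls. Each $w\in V^+$ with $d(w)>2n_*$ has height at least $d(w)^b/6$. Therefore an integer $y$ with $d(y)$ large is at distance more than $d(y)^b/20$ from $\ol{V^+}$.

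Say that $(x^-,x^+)$ is \emph{good} if $\mc J$ occurs and none of the following does:
\begin{enumerate}[(1)]
\item $\sigma$ meets $\{d\le2n_*\}$, or some test ball is leaky;
\item some ignition $(y,s)$ with $s\le t_c$, $|y|\le9.5n$ and $d(y)\ge r_0$ has radius at least $d(y)^b/20$;
\item there is an ignition $(y,s)$ with $s\le t_c$ and $d(y)<r_0$.
\end{enumerate}
By \eqref{eq:decouple2} and Lemma~\ref{lem:leaky}, the probability that $\mc J$ and (1) both occur is at most
\[
C\delta n^{-2/3}\Big(n_*^2+\sum_\rho\rho^{2(1-b)}\rho^{-b/2}\Big)\le C\delta n^{-2/3}.
\]
We fix $\hat t$ so close to $t_c$ that this is at most $\frac14c_0n^{-2/3}$. This choice does not depend on $\zeta$. By \eqref{eq:decouple2} and Lemma~\ref{lem:ignition}, the probability that $\mc J$ and (2) both occur is at most $Cn^{-2/3}\sum_{k\ge r_0}k^{-1.04}$, which is at most $\frac14c_0n^{-2/3}$ for a large constant $r_0$. The event (3) is independent of $\mc J$, (1) and (2), and it fails with probability at least $c$. So each pair is good with probability at least $cn^{-2/3}$.

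We claim that a good pair produces a firewall. Let $\chi$ be the $t_c$-cluster of $x^+$ in $V^+$. Conditions (a) and (c) of Definition~\ref{def:wall} hold. Without recoveries, we take for $\gamma$ a semi-circuit contained in $\chi$. With recoveries, it is enough to find a semi-circuit in $\ol\chi\setminus\sigma$. If there is none, then by duality some path from $B_{2n}$ to $B_{9n}^c$ meets $\ol\chi$ only in $\sigma$. Choose such a path with the fewest vertices in $\ol\chi$. It meets the path given by $\mc J$ at some vertex $v\in\sigma$. Since (1) fails, $d(v)>2n_*$, so $v\in B_{h/2}(z)$ for a test ball $B_h(z)$. The set $\chi$ and the excursion of our path through $v$ show that this ball is leaky; condition (c) of Definition~\ref{def:leaky} follows from minimality. This is a contradiction, and the claim is proved.

Finally, let $Z$ be the number of good pairs, so that $\EE Z\ge cn^{4/3}$. We have $Z\le Z^-Z^+$, where $Z^\pm$ counts the integers in $\pm[5n,6n]$ with a $t_c$-occupied arm to distance $n$. These two variables are independent, and by (ii),
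\[
\EE\big[(Z^\pm)^2\big]\le C\sum_{x,x'}(1+|x-x'|)^{-1/3}n^{-1/3}\le Cn^{4/3}.
\]
Hence $\PP(Z>0)\ge(\EE Z)^2/\EE[Z^2]\ge c$. The last assertion follows because the events $\mc W_{10^jr}$, $j\ge0$, are independent.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:finite}}

An \emph{$n$-spine} is an infinite $t(n)$-occupied path that stays at height at least $2n$. We apply the Borel--Cantelli lemma along powers of two, using Proposition~\ref{prop:wall}, Lemma~\ref{lem:ignition} (note that $1.08<\frac{13}{12}$) and (v). Almost surely, for all large $n$:
\begin{enumerate}[(R1)]
\item there is a firewall in $A_{n,n^{1.001}}$;
\item every ignition $(y,s)$ with $|y|\le n^{1.08}$ and $s\le t(n)$ has radius less than $n$;
\item some $n$-spine starts in $B_{n^{1.001}}$.
\end{enumerate}
From now on, in statements about solutions, ``large'' means larger than an almost surely finite threshold that depends on the clocks but not on the solution. We only consider firewalls at large scales.

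\begin{lemma}\label{lem:wall}
Let $W=(\chi,\gamma)$ be a firewall. In every solution, $\chi$ is occupied at time $t_c$. Let $\tau=\tau_W$ be the time at which it burns ($\tau=\infty$ if this does not happen in $I$).
\begin{enumerate}[(a)]
\item No fire meets $\gamma$, except possibly the one that burns $\chi$ at time $\tau$. From time $\tau$ on, $\gamma$ is vacant.
\item Let $t_c\le t<\tau$, and let $\pi$ be a $t$-occupied path ending on $\gamma$ that no fire meets up to time $t$. Then $\pi$ burns together with $\chi$, and not before.
\item Two solutions with the same value of $\tau$ agree inside $\gamma$ at all times in $I$.
\end{enumerate}
\end{lemma}

\begin{proof}
The $t_c$-occupied clusters are finite. So all solutions agree up to time $t_c$, and all fires until then are caused by ignitions. Let $n$ be the scale of $W$. By (R2), an ignition $(y,s)$ with $s\le t_c$ has radius less than $\max(|y|,n)^{1/1.08}$. Together with Definition~\ref{def:wall}(c), this shows that no fire meets $\ol\chi$ up to time $t_c$.

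Between $t_c$ and $\tau$, each occupied vertex of $\gamma$ belongs to the cluster of $\chi$. These vertices therefore burn exactly at time $\tau$, and there are no births on $\gamma$. This gives (a). In (b), the path $\pi$ is occupied at time $t$ and lies in the cluster of $\chi$.

For (c), the state of $\gamma$ is the same in both solutions at all times. At times other than $\tau$, the clusters that burn inside $\gamma$ are those that are ignited there. At time $\tau$, the vertices joined inside $\gamma$ to an occupied vertex of $\gamma$ burn as well. We conclude by induction over the successive rings inside $\gamma$.
\end{proof}

In particular, any fire that crosses $\gamma$ is the fire that burns $\chi$. We say that it \emph{burns $W$}.

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
Choose a firewall at each scale $10^j$ where one exists, without looking at the ignitions after $t_c$. The set $\chi$ of each of them contains an integer $x$, and any ignition $(x,s)$ with $s>t_c$ forces $\tau\le s$. These ignitions are independent of our choices. So almost surely,
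\begin{equation}\label{eq:many}
\text{for every $t>t_c$, infinitely many of these firewalls satisfy $\tau<t$ in every solution.}
\end{equation}
Fix $n$. By RSW, almost surely some $t_c$-vacant semi-circuit surrounds $B_n$, and it remains $t$-vacant for some $t>t_c$. It confines the clusters meeting $B_n$ up to time $t$. From time $t$ on, they are confined by the semi-circuit $\gamma$ of a firewall given by \eqref{eq:many}, thanks to Lemma~\ref{lem:wall}(a).
\end{proof}

Hence all fires are finite, and each one is caused by an ignition. In particular, there is at most one fire at any given time.

\section{Great fires}\label{sec:great}

\subsection{Great fires and firewalls}

We first show that, close to $t_c$, the great fires are exactly the fires that burn firewalls. One direction is immediate from (R1) and Lemma~\ref{lem:wall}. For the other one we use spines.

\begin{lemma}\label{lem:spine}
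Let $n$ be large, and let $W=(\chi,\gamma)$ be a firewall with $\ol\chi\subseteq B_{n^{1.07}}$ and $t(n)<\tau_W<\infty$. If an $n$-spine starts inside $\gamma$, then its starting point belongs to the fire that burns $W$.
\end{lemma}

\begin{proof}
Stop the spine when it first reaches $\gamma$. A fire that meets this path by time $t(n)$ lies inside $\gamma$. By (R2), it cannot reach height $2n$. So there is no such fire, and Lemma~\ref{lem:wall}(b) applies.
\end{proof}

\begin{lemma}\label{lem:great}
If a fire $F$ burns a firewall at a time $s$ with $\ell(s)$ large, then $F$ is great.
\end{lemma}

\begin{proof}
Let $(\chi,\gamma)$ be the firewall, $\ell=\ell(s)$, and $\rho=\max_{v\in F}|v|$. Since $F$ contains a semi-circuit, its diameter is at least $\rho$. So it comes from an ignition $(y,s)$ with $|y|\le\rho+1$ and radius at least $\rho/2$. If $\rho\le\ell^{1.06}$, this contradicts (R2) with $n=\min(\ell,\rho/2)$. Hence $F\not\subseteq B_{\ell^{1.06}}$.

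Next, let $r=\min_{v\in F}|v|$, and suppose that $r>\ell^{1.02}$. Then $F$ burns a firewall contained in $B_{r^{1.001}+1}$. Indeed, either $\chi\subseteq B_{r^{1.001}}$, or $F$ crosses the firewall that (R1) provides in $A_{r,r^{1.001}}$. Take $n=\max(2\ell,r^{0.95})$, so that $t(n)<s$, $n^{1.07}>r^{1.001}+1$ and $n^{1.001}<r-1$. By (R3) and Lemma~\ref{lem:spine}, $F$ meets $B_{n^{1.001}}$. This contradicts the definition of $r$.
\end{proof}

We now describe the pocket left by a great fire. For $2^{10}\le K\le R^{0.001}$, let $\mc C(R,K)$ be the event that there exist:
\begin{itemize}
\item a $t(R)$-vacant semi-circuit in $A_{R/K,R}$;
\item a $4R$-spine starting in $B_{\sqrt KR}$;
\item a firewall in $A_{\sqrt KR,KR}$.
\end{itemize}
It depends only on the clocks outside $B_{R/K}$. By (iv), (v) and Proposition~\ref{prop:wall}, it fails with probability at most $CK^{-c}$.

\begin{lemma}\label{lem:pocket}
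Let $R$ be large, and suppose that $\mc C(R,K)$ occurs. Consider a solution having a great time $s$ with $R\le\ell(s)\le2R$. Then every fire that meets $B_{R/K}$, at any time in $I$, is contained in $B_{KR}$. Moreover, every great fire after time $s$ meets $B_{R/K}$.
\end{lemma}

\begin{proof}
By (R1), the great fire at time $s$ burns a firewall $W$ in $A_{\ell(s)^{1.02},R^{1.025}}$. By Lemma~\ref{lem:spine} with $n=4R$, this fire meets $B_{\sqrt KR}$. So it also burns the firewall in $A_{\sqrt KR,KR}$. That firewall confines the fires after time $s$, and the vacant semi-circuit confines those up to time $s\le t(R)$.

Let $s'>s$ be a great time. If $\ell(s')\ge R^{0.97}$, the fire at time $s'$ meets $B_{\ell(s)^{1.02}}$ and leaves $B_{R^{1.028}}$. It would cross $W$ a second time, which is impossible. So $\ell(s')<R^{0.97}$, and then $\ell(s')^{1.02}\le R/K$.
\end{proof}

\subsection{A single decisive ignition}

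The next lemma says that, with probability bounded below, the first large ignition in a window is connected to a long path that no earlier ignition has damaged. We will use it both to force fires and to couple solutions.

\begin{lemma}\label{lem:spark}
Let $\lambda\ge50$ and $p>0$. There exist $\Lambda\ge3$ and $c>0$, depending on $\lambda$, $p$ and $\zeta$, such that the following holds for all large $r$, with $m=\Lambda r^{12/13}$. For every set of integers $Y$ with $[r,4r]\cap\ZZ\subseteq Y\subseteq[-\lambda r,\lambda r]$, there is an event $\mc D$, depending only on the clocks within distance $m$ of $Y\cup A_{r,52r}$, such that:
\begin{enumerate}[(a)]
\item $\PP(\mc D\cap\mc F)\ge c$ for every event $\mc F$ with $\PP(\mc F)\ge p$ that does not depend on the clocks in $A_{r,4r}$.
\item On $\mc D$, there are an ignition $(x,s)$ with $x\in[2r,3r]$ and $t(m)<s\le t(m/3)$, and a $t(m)$-occupied path $\pi$ from $x$ to $B_{50r}^c$ that avoids $B_r$. Every other ignition in $Y$ up to time $t(m/3)$ has radius less than $m$, and its shadow misses $\pi$.
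\end{enumerate}
\end{lemma}

\begin{proof}
For an integer $x\in[2r,3r]$, let $\mc A_x$ be the event that the translate of $\mc A(m)$ to $x$ occurs, and that a $t(m)$-occupied path joins $B_{m/2}(x)$ to $B_{r/2}(x)^c$ in the cone $\{\im v\ge|\re v-x|\}$. By Lemma~\ref{lem:flat}, (v) and the Harris inequality, $\PP(\mc A_x)\ge c_1m^{-1/3}$. This event is independent of $\mc F$.

Let $\mc H$ be the event that $[1.5r,51r]\times[r/8,r/4]$ has a $t(m)$-occupied horizontal crossing. By (i), $\PP(\mc H^c)\le Ce^{-cr/m}$. On $\mc A_x\cap\mc H$, this crossing meets the path in the cone. We thus obtain a $t(m)$-occupied path $\pi$ from $x$ to $B_{50r}^c$, contained in $(x+U)\setminus B_r$.

Let $r_0>4n_*$ be a constant. Let $\mc N_x$ be the event that, for each $y\in Y$ with $|y-x|\ge r_0$, all ignitions at $y$ up to time $t(m/3)$ have radius less than
\[
m_y=\min\big(|y-x|^b/10,\ m/3\big).
\]
By \eqref{eq:U}, their shadows then miss $x+U$. Since $t(m/3)\le t(m_y)$, Lemma~\ref{lem:ignition} and \eqref{eq:decouple} give
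\[
\PP(\mc A_x\cap\mc N_x^c)\le Cm^{-1/3}\sum_ym_y^{-13/12}\le Cm^{-1/3}\big(r_0^{-0.04}+\lambda\Lambda^{-13/12}\big).
\]
Choosing $r_0$ and $\Lambda$ large, we get for all large $r$
\[
\PP(\mc A_x\cap\mc H\cap\mc N_x\cap\mc F)\ge\tfrac12pc_1m^{-1/3}.
\]
Finally, let $\mc I_x$ be the event that exactly one ignition $(y,s)$ has $|y-x|<r_0$ and $s\le t(m/3)$, and that it satisfies $y=x$ and $s>t(m)$. This event is independent of the previous ones, and $\PP(\mc I_x)\ge cm^{-3/4}$.

Let $\mc D$ be the union over $x$ of the events $\mc A_x\cap\mc H\cap\mc N_x\cap\mc I_x$. Then (b) holds. The union is disjoint, since $(x,s)$ is the only ignition in $Y$ up to time $t(m/3)$ with radius at least $m$. Hence $\PP(\mc D\cap\mc F)\ge c\,r\,m^{-13/12}=c\Lambda^{-13/12}$.
\end{proof}

\begin{lemma}\label{lem:force}
For $R$ large and $2^{10}\le K\le R^{0.001}$, there is an event $\mc S(R,K)$ that depends only on the clocks in $A_{R/K^2,R/K}$ and fails with probability at most $CK^{-c}$, with the following property. On $\mc S(R,K)$, in every solution some firewall in $A_{R/K^2,R/K}$ burns by time $t(K^{-2}R^{12/13})$.
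\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:spark} with $Y=\{y:r/10\le|y|\le50r\}$ and $\mc F=\mc W_{r/10}\cap\mc W_{5r}$. The event $\mc D\cap\mc F$ has probability at least $c$, and it depends only on the clocks in $A_{r/20,100r}$.

Suppose that it occurs, and that neither of the two firewalls has burnt by time $t(m)$. Stop $\pi$ when it first reaches the semi-circuit $\gamma$ of the outer firewall. A fire meeting this path by time $t(m)$ would lie between the two firewalls, so it would be ignited in $Y$. This is excluded by $\mc D$. By Lemma~\ref{lem:wall}(b), the outer firewall burns together with $x$, hence at time $s$ at the latest. In all cases, one of the two firewalls burns by time $t(m/3)\le t(r^{12/13})$.

The annulus $A_{R/K^2,R/K}$ contains at least $c\log K-C$ disjoint annuli of the form $A_{r/20,100r}$. Let $\mc S(R,K)$ be the event that $\mc D\cap\mc F$ occurs for one of them.
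\end{proof}

\subsection{Proof of Theorem~\ref{thm:phase}}

\begin{proposition}\label{prop:step}
For $R$ large and $2^{10}\le K\le R^{0.001}$, there is an event $\mc G(R,K)$ that depends only on the clocks outside $B_{R^{0.98}}$ and fails with probability at most $CK^{-c}$, with the following property. On $\mc G(R,K)$, in every solution, any great time $s$ with $R\le\ell(s)\le2R$ is followed by another one, and the next great time $s'$ satisfies
\[
K^{-2}R^{12/13}\le\ell(s')\le K^2R^{12/13}.
\]
\end{proposition}

\begin{proof}
Put $m=K^2R^{12/13}$. Let $\mc Q$ be the event that every ignition with $R^{0.99}\le|y|\le KR+1$, up to time $t(m)$, has radius less than $m$. By Lemma~\ref{lem:ignition}, $\PP(\mc Q^c)\le CKRm^{-13/12}=CK^{-7/6}$. Ignitions with $|y|\le R^{0.99}$ satisfy the same bound, by (R2). We take
\[
\mc G(R,K)=\mc C(R,K)\cap\mc Q\cap\mc S(R,K).
\]
On this event, by Lemma~\ref{lem:pocket}, every fire that meets $B_{R/K}$ by time $t(m)$ has diameter less than $2m$. A great fire during $(s,t(m)]$ would meet $B_{R/K}$, again by Lemma~\ref{lem:pocket}, and it would have diameter larger than $2m$. So there is no such fire.

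By Lemma~\ref{lem:force}, some fire burns a firewall in $A_{R/K^2,R/K}$ by time $t(K^{-2}R^{12/13})$. It meets $B_{R/K}$ and has diameter at least $R/K^2>2m$, so it occurs after time $t(m)>s$. It is great by Lemma~\ref{lem:great}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:phase}]
By \eqref{eq:many} and Lemma~\ref{lem:great}, there are great times arbitrarily close to $t_c$. Only finitely many of them lie in any interval $[t,\hat t\,]$ with $t>t_c$, since the corresponding fires all meet the finite set $B_{\ell(t)^{1.02}}$. So the great times form a sequence decreasing to $t_c$.

Take $K=(\log R)^{C_1}$, with $C_1$ a large constant. By Borel--Cantelli, $\mc G(R,K)$ occurs for all large powers of two $R$. Thus, in every solution, a great time $s$ with $u=\log\ell(s)$ large is followed by a next great time $s'$, and $u'=\log\ell(s')$ satisfies
\begin{equation}\label{eq:recursion}
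\big|u'-\tfrac{12}{13}u\big|\le C\log u .
\end{equation}
Hence $\log\ell(s_k)$ grows geometrically with $k$, and the announced recursion follows. By \eqref{eq:recursion}, $\Phi(\ell(s))$ and $\Phi(\ell(s'))$ are at distance at most $C\log u/u$ in $\RR/\ZZ$. These errors are summable, so the phase $\phi$ exists. More precisely, for every great time $s$ with $u=\log\ell(s)$ large,
\begin{equation}\label{eq:rate}
\operatorname{dist}\big(\Phi(\ell(s)),\phi\big)\le C\frac{\log u}{u}.
\end{equation}
Finally, let $z\in\ZZ$. A fire that is great as seen from $z$, at a time $s$ close enough to $t_c$, crosses $A_{\ell(s)^{1.03},\ell(s)^{1.05}}$. It burns a firewall by (R1), so it is great as seen from $0$. The two phases therefore coincide.
\end{proof}

\section{Classification of half-plane forest fires}\label{sec:class}

\subsection{Uniqueness for a given phase}

\begin{proposition}\label{prop:unique}
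For each $\phi$, there is almost surely at most one solution with phase $\phi$.
\end{proposition}

\begin{proof}
Represent $\phi$ by a number in $[0,1)$, and let $v_j=(13/12)^{j+\phi}$. By \eqref{eq:recursion} and \eqref{eq:rate}, in a solution with phase $\phi$ we can relabel the great times close to $t_c$ as $s^{(j)}$, for all large $j$, in such a way that $s^{(j-1)}$ is the next one after $s^{(j)}$ and
\begin{equation}\label{eq:apriori}
e_j:=\big|\log\ell(s^{(j)})-v_j\big|\le Cj .
\end{equation}
Recall that ``large'' does not depend on the solution. We first improve \eqref{eq:apriori} to a bound of order $1$, and then make all these solutions coalesce.

\medskip\noindent\emph{Step 1: contraction.} Let $a$ be a large constant, and let $k$ be large. For $j>k$, and for each power of two $R$ with $|\log R-v_j|\le\sqrt{v_j}$, define $K_{j,R}$ by
\[
\log K_{j,R}=a+\tfrac1{100}\big(j-k+|\log R-v_j|\big).
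\]
Then $2^{10}\le K_{j,R}\le R^{0.001}$. By Proposition~\ref{prop:step} and a union bound, all the events $\mc G(R,K_{j,R})$ occur with probability at least $1-Ce^{-ca}$. We fix $a$ so that this is at least $\frac34$. Since $0.98\cdot\frac{13}{12}>1.05$, these events depend only on the clocks outside the ball of radius $e^{1.05v_k}$.

Suppose that they all occur, and consider a solution with phase $\phi$. By \eqref{eq:apriori}, for each $j>k$ one of these events applies to $s^{(j)}$. It gives
\[
e_{j-1}\le\tfrac{12}{13}(e_j+1)+2a+\tfrac2{100}(j-k+e_j+1)\le0.95\,e_j+2a+2+(j-k).
\]
We iterate this inequality, and use \eqref{eq:apriori} to discard the remainder. We obtain
\begin{equation}\label{eq:tight}
e_k\le\sum_{i\ge1}0.95^{\,i-1}(2a+2+i)=40a+440 .
\end{equation}

\medskip\noindent\emph{Step 2: a common pocket.} Let $a'=40a+441$. Choose a constant $K$ so large that, with probability at least $\frac34$, $\mc C(R,K)$ occurs for all powers of two $R$ with $|\log R-v_k|\le a'$. Let $\mc E_k$ be the intersection of these events with those of Step 1, and set
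\[
r=\frac{e^{v_k-a'}}{100K},\qquad\lambda=101\,e^{2a'}K^2 .
\]
Then $\PP(\mc E_k)\ge\frac12$, and $\mc E_k$ depends only on the clocks outside $B_{100r}$. On $\mc E_k$, \eqref{eq:tight} and Lemma~\ref{lem:pocket} show the following. In every solution with phase $\phi$, every fire that meets $B_{100r}$ is ignited in $Y=[-\lambda r,\lambda r]\cap\ZZ$.

\medskip\noindent\emph{Step 3: coalescence.} Let $\mc F_k=\mc E_k\cap\mc W_{5r}$. By independence, its probability is bounded below, and it does not depend on the clocks in $B_{4r}$. Lemma~\ref{lem:spark} provides an event $\mc D_k$ with $\PP(\mc D_k\cap\mc F_k)\ge c$, where $c$ does not depend on $k$.

Suppose that $\mc D_k\cap\mc F_k$ occurs. Let $W$ be a firewall at scale $5r$, and let $(x,s)$, $\pi$ and $m$ be as in Lemma~\ref{lem:spark}. Consider a solution with phase $\phi$. Its fires before time $s$ that meet $B_{100r}$ are ignited in $Y$, so they miss $\pi$ and have diameter less than $2m<r$. None of them can burn $W$, hence $\tau_W\ge s$. By Lemma~\ref{lem:wall}(b), $W$ burns together with $x$, so $\tau_W=s$. This value is the same for all solutions with phase $\phi$. By Lemma~\ref{lem:wall}(c), they all agree in $B_{5r}$ at all times in $I$.

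\medskip
By Fatou's lemma, the event $\mc U$ that $\mc D_k\cap\mc F_k$ occurs for infinitely many $k$ has probability at least $c$. Since $r\to\infty$ with $k$, there is at most one solution with phase $\phi$ on $\mc U$. The phase does not depend on the choice of origin, so the same is true on each horizontal translate of $\mc U$. By ergodicity of the clocks, the union of these translates has probability $1$.
\end{proof}

\begin{remark}
Step 1 also shows that the variables $e_k$ are tight. So the great fires of $\eta^\phi$ take place at the times $t_c+\exp\big(-\frac34(\frac{13}{12})^{k+\phi}+O(1)\big)$, with errors that are bounded in probability.
\end{remark}

\subsection{Proofs of Theorems~\ref{thm:main} and~\ref{thm:limits}}

\begin{proof}[Existence, and proof of Theorem~\ref{thm:limits}]
Let $N\to\infty$ along a sequence with $\Phi(N)\to\phi$. Such a sequence exists for every $\phi$, for instance $N_j=\lfloor\exp((13/12)^{j+\phi})\rfloor$. Put $K=\log N$ and $m=K^2N^{12/13}$. Let $\mc Q_N$ be the event that, in $D_N$, every ignition up to time $t(m)$ has radius less than $m$. There are $O(N)$ ignition clocks, and near each of them $D_N$ is contained in a lattice half-plane. So Lemma~\ref{lem:ignition} gives $\PP(\mc Q_N^c)\le CK^{-13/6}$. Also, $\PP(\mc S(N/10,K))\to1$. It is enough to prove almost sure convergence along a further subsequence of any given subsequence. We may therefore assume that, almost surely, $\mc Q_N$ and $\mc S(N/10,K)$ occur for all large $N$.

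On $\mc Q_N$, no fire ignited outside $B_{N/5}$ reaches $B_{N/10}$ by time $t_c$. Hence Lemma~\ref{lem:wall}(a),(b) hold for $\eta^N$ and the firewalls contained in $B_{N/10}$. The results of Section~\ref{sec:great} then apply to $\eta^N$, for these firewalls and for times $s$ with $\ell(s)\le N^{0.93}$, because their proofs use only the part of the system lying in $B_{N/3}$.

By Lemma~\ref{lem:force}, $\eta^N$ burns a firewall in $A_{N/(10K^2),N/(10K)}$ at some time $s\le t(K^{-2}(N/10)^{12/13})$. The corresponding fire has diameter larger than $2m$, so $s>t(m)$. Thus $s$ is a great time, by Lemma~\ref{lem:great}, and
\[
\big|\log\ell(s)-\tfrac{12}{13}\log N\big|\le C\log\log N .
\]
This is \eqref{eq:recursion} with $u=\log N$, and the subsequent great times satisfy \eqref{eq:recursion} as well. Consequently, for each large $n$ and all sufficiently large $N$, the process $\eta^N$ has a great time $s$ with
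\begin{equation}\label{eq:chain}
n\le\ell(s)\le n^2,\qquad\operatorname{dist}\big(\Phi(\ell(s)),\Phi(N)\big)\le C\frac{\log\log n}{\log n}.
\end{equation}

The proof of Theorem~\ref{thm:finite} also applies. For each $n$ there is $n'$ such that, for all large $N$, every cluster of $\eta^N$ meeting $B_n$ is contained in $B_{n'}$. The vertices of $B_n$ can thus burn only at the ignition times of a fixed finite set of clocks. So on a bounded time interval, the restriction of $\eta^N$ to $B_n$ takes only finitely many values as $N$ varies.

Fix a realization of the clocks. By a diagonal argument, every subsequence has a further subsequence along which all these restrictions are eventually constant. The limit is a solution, because the confinement above makes the rules of Definition~\ref{def:solution} local. Being a great time with $\ell(s)\le n^2$ is also a local property. So \eqref{eq:chain} passes to the limit, and the limit has phase $\phi$.

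This proves that a solution $\eta^\phi$ with phase $\phi$ exists. By Proposition~\ref{prop:unique}, all subsequential limits are equal to it, which gives the convergence in Theorem~\ref{thm:limits}. If $\Phi(N_j)$ does not converge, it has two distinct limit points. The corresponding limits of $\eta^{N_j}$ have different phases, hence different laws.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{thm:main}]
The process $\eta^\phi$ is a limit in probability of adapted processes. By uniqueness, it does not depend on the auxiliary clocks of the domains $D_N$. So it is adapted to the clocks of $\HH$. A horizontal translate of $\eta^\phi$ is a solution for the translated clocks, and it has phase $\phi$ by Theorem~\ref{thm:phase}. Uniqueness then gives (i).

The phase is a measurable function of the trajectory alone, which gives (ii).

For (iii), let $\varphi$ be the phase of $\eta$. It is invariant under translations. Conditionally on an event $\{\varphi\in A\}$ of positive probability, the law of the clocks is therefore translation invariant, and absolutely continuous with respect to their original law. By ergodicity, the two laws are equal. So $\varphi$ is independent of the clocks. Conditionally on $\varphi=\phi$, the clocks keep their law and $\eta$ is a solution with phase $\phi$. Proposition~\ref{prop:unique} gives $\eta=\eta^\phi$, which completes the proof.
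\end{proof}

\end{document}
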